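# Non-interactive simulation: near-optimal sample complexity for two parties, and decidability for any number of parties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose two parties can generate a distribution on $K$ outcomes from a finite correlated source $P$ without communicating. We show that $O_P(\delta^{-2}\log^2K)$ samples suffice to generate it within total variation distance $\delta$. The best previous bound was $(K/\delta)^{O_P(1)}$. For every nontrivial binary symmetric source we prove a lower bound that matches ours up to logarithmic factors when $K$ is a suitable power of $1/\delta$. We also show that approximate non-interactive simulation is decidable for every finite source shared by any number of parties.

## 1. Introduction

A *source* is a distribution $P$ on a finite set $\Omega=\mathcal X_1\times\dots\times\mathcal X_m$, where $m\ge2$ and every letter has positive marginal probability. Put
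$$S=\operatorname{supp}P,\qquad s=|S|,\qquad \alpha=\min_{z\in S}P(z).$$
Thus $s\le1/\alpha$. When $m=2$, the *maximal correlation* $\rho$ is the norm of the conditional expectation operator $v\mapsto \mathbb E[v(X_1)\mid X_2]$ on mean-zero functions in $L^2$.

In an *$n$-sample strategy* $f$, party $j$ sees the $j$-th components $x\in\mathcal X_j^n$ of $n$ independent samples. It outputs $u\in\mathcal U_j$ with probability $f_j(u\mid x)$, using private randomness. Write $Q_f(P)$ for the joint output law, and let $K=\prod_j|\mathcal U_j|\ge2$.

For given output alphabets, let $N_P(\delta)$ be the least $N$ with the following property: for every strategy $f$, on any number of samples, some $N$-sample strategy $g$ satisfies $d_{\rm TV}(Q_f(P),Q_g(P))\le\delta$. In all our upper bounds, $g$ is deterministic whenever $f$ is.

### Previous results

For two parties, Ghazi, Kamath and Sudan [GKS] gave a computable bound on $N_P(\delta)$ for binary outputs. The bounds for general outputs are as follows.

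| Reference | Bound for a fixed two-party source |
|---|---|
| De, Mossel and Neeman [DMN] | computable, of Ackermann type |
| Ghazi, Kamath and Raghavendra [GKR] | $\exp(\operatorname{poly}(K/\delta))$ |
| Wang [W], November 2026 | $C_P(K/\delta)^{A_P}$ |
| **This paper** | $C_P\,\delta^{-2}\log^2K$ |

Wang's exponent $A_P$ depends on the source. For binary outputs Wang obtains a smaller source-dependent exponent, which always exceeds $8$.

There is related work in other models. Heilman and Tarter [HT] treat Gaussian sources. Dong, Jiang, Qin, Yao and Zhou [DJQYZ] show that polynomially many noisy EPR pairs suffice to approximate the value of a game. Kundu and Lalonde [KL] prove sample lower bounds for communication protocols computing Equality.

Kamath and Anantharam [KA] considered simulation by three parties. We know of no earlier decidability result for general sources with three or more parties. The two-party proofs discard the high-degree parts of a strategy. With three parties, high-degree functions can be perfectly correlated, as parities are under the constraint $x_1\oplus x_2\oplus x_3=0$; see [BKLM].

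### New results

Throughout, $0<\delta<1/2$, and $C$ denotes an absolute constant that may change from line to line.

**Theorem 1 (upper bound).**

(a) For every two-party source with $\rho<1$,
$$N_P(\delta)\le \frac{C\log^2K}{\alpha^6(1-\rho)^2\,\delta^2}.$$
If $\rho=1$, then $N_P(\delta)\le C\alpha^{-1}\log(K/\delta)$.

(b) For every $m$-party source with $S=\Omega$,
$$N_P(\delta)\le \frac{Cm^4\log^2K}{\alpha^6\,\delta^2}.$$

Let $\mathrm{DSBS}(\rho)$ be the law of two uniform $\pm1$ bits with correlation $\rho$.

**Theorem 2 (lower bound).** For every $\rho\in(0,1)$ there are $c,A>0$ such that the following holds for all small $\delta$. There is a target $Q$ with $K\le\delta^{-A}$ that a deterministic strategy generates exactly from $\mathrm{DSBS}(\rho)$, and every strategy that comes within $\delta$ of $Q$ uses at least
$$\frac{c}{\delta^2\log^2(1/\delta)}$$
samples.

For these alphabets, Theorems 1 and 2 give $N_P(\delta)=\delta^{-2+o(1)}$. So the exponent of $\delta$ in Theorem 1 cannot be improved.

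**Theorem 3 (any number of parties).** For every finite $m$-party source,
$$N_P(\delta)\le\Big(\frac{CK}{\alpha^4\delta}\Big)^{16sK}.$$

**Corollary 4.** Given a rational $m$-party source $P$, a rational target $Q$ and a rational $\delta$, one can compute $\inf_f d_{\rm TV}(Q_f(P),Q)$ to within $\delta$, together with a strategy attaining the infimum to within $\delta$.

*Proof.* Take $N$ from Theorem 3 with error $\delta/2$. Enumerate the $N$-sample strategies whose probabilities are multiples of $1/\lceil 2mK/\delta\rceil$. Rounding a strategy to this grid changes its output law by at most $\delta/2$. ∎

### Methods

For Theorem 1, the parties randomly hash the $n$ coordinates onto $D$ real samples and locally correct their empirical marginals. Controlling the mean and variance of a random substitution is the approach of [GKR] in Gaussian space. Hashing with random signs is used in [DJQYZ] when the marginals are uniform. Our new ingredients are the marginal correction, a Lipschitz estimate in the source, and a variance estimate for arbitrary bounded functions.

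Theorem 2 combines the Friedgut–Kalai–Naor theorem with the sign-pattern counting argument of Alon, Frankl and Rödl [AFR].

Theorem 3 only fixes samples to constants and identifies samples with one another. We balance these two operations so that their second-order effects cancel.

## 2. Standard tools

Put $L=\lceil\ln K\rceil+2$. We use the orthogonal Efron–Stein decomposition $\Phi=\sum_{J\subseteq[n]}\Phi_J$ on product spaces [O, Chapter 8]. The component $\Phi_J$ depends only on the coordinates in $J$ and has mean zero in each of them. The *weight of degree $d$* is $\sum_{|J|=d}\|\Phi_J\|_2^2$.

**(T1) Hypercontractivity** [O, Chapter 10]. Suppose all atoms of each factor have mass at least $\lambda$, and let $r>2$. Then
$$\sum_J(\lambda/r)^{|J|}\|\Phi_J\|_2^2\le\|\Phi\|_{r/(r-1)}^2 .$$
In particular, a $[0,1]$-valued function of mean $q$ has degree-$d$ weight at most $(r/\lambda)^dq^{2-2/r}$.

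**(T2) Hoeffding's inequality** [H]. A hypergeometric variable $Z$ with at most $D$ draws satisfies $\Pr[|Z-\mathbb EZ|\ge tD]\le2e^{-2Dt^2}$.

**(T3) The FKN theorem** [FKN]. A function $\{\pm1\}^D\to\{\pm1\}$ with degree-one weight at least $1-\eta$ agrees with a coordinate, or with its negation, with probability at least $1-C\eta$.

**(T4) Warren's theorem** [Wa]. If $v\le M$, then $M$ real polynomials of degree at most $2$ in $v$ variables realize at most $(8eM/v)^v$ sign patterns in $\{\pm1\}^M$.

**(T5) Random sign matrices** [V, Theorem 4.6.1]. For $n\le n'$, a uniformly random $n\times n'$ sign matrix has operator norm at most $\sqrt{n'}+C\sqrt n$ with probability at least $1-2e^{-n}$.

## 3. The output law is Lipschitz in the source

A small change to a marginal can be detected from many samples. If the marginals stay fixed, however, the output law is Lipschitz in the source, uniformly in the number of samples.

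**Lemma 5.** Let $P,P'$ be distributions on $\mathcal X\times\mathcal Y$ with the same two marginals, both positive. Suppose $P$ has maximal correlation $\rho<1$. Put
$$\beta=\min_xP_X(x),\qquad \varepsilon=\max_y\sum_x|P'(x\mid y)-P(x\mid y)|.$$
Then every strategy $f$ satisfies
$$\|Q_f(P')-Q_f(P)\|_1\le\frac{256L\varepsilon}{\beta(1-\rho^2)}.$$

*Proof.* Assume $\varepsilon>0$. Let $T$ and $T'$ be the operators $v\mapsto\mathbb E[v(X)\mid Y]$ under $P$ and $P'$. For complex $\zeta$, set $T_\zeta=T+\zeta(T'-T)$. Put
$$p=1+\frac1L,\qquad \varepsilon_0=\frac{\beta(1-\rho^2)}{64L}.$$
We claim that, on complex-valued functions,
$$\|T_\zeta\|_{L^p(P_X)\to L^p(P_Y)}\le1\qquad\text{whenever }|\zeta|\le\varepsilon_0/\varepsilon. \tag{1}$$

Take $v$ with $\|v\|_\infty=1$, and write $\mu=\mathbb Ev$ and $\gamma=\|v-\mu\|_\infty\le2$. The function $\varphi(w)=|w|^p$ on $\mathbb C=\mathbb R^2$ is $C^1$. Away from zero, its Hessian has eigenvalues $p|w|^{p-2}$ and $p(p-1)|w|^{p-2}$. Hence $\varphi(w)-|w|^2/(2L)$ is convex on the unit disc. Jensen's inequality gives
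$$\mathbb E|v|^p-\mathbb E|Tv|^p\ge\frac{\mathbb E|v|^2-\mathbb E|Tv|^2}{2L}\ge\frac{(1-\rho^2)\beta\gamma^2}{2L}=32\varepsilon_0\gamma^2. \tag{2}$$

Let $w=\zeta(T'-T)v$. Since the marginals agree, $\mathbb Ew=0$. Since $T'-T$ annihilates constants, $\|w\|_\infty\le\varepsilon_0\gamma$. We show that
$$\mathbb E|Tv+w|^p-\mathbb E|Tv|^p\le32\varepsilon_0\gamma^2. \tag{3}$$

If $\gamma\ge1/8$, this holds because $\varphi$ is $4$-Lipschitz on the disc of radius $2$.

If $\gamma<1/8$, then $|\mu|\ge7/8$. Both $Tv$ and $Tv+w$ take values in the disc of radius $2\gamma$ about $\mu$, where the Hessian has norm at most $4$. Therefore
$$\varphi(Tv+w)-\varphi(Tv)\le\langle\nabla\varphi(\mu),w\rangle+8\gamma|w|.$$
The first term has mean zero, so (3) holds again. Together, (2) and (3) prove (1).

By Fubini's theorem, applied one coordinate at a time, $T_\zeta^{\otimes n}$ is also an $L^p$ contraction. Define the vector-valued polynomial
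$$Q_\zeta(u_1,u_2)=\mathbb E_{P_Y^n}\big[f_2(u_2\mid\cdot)\;T_\zeta^{\otimes n}f_1(u_1\mid\cdot)\big].$$
Then $Q_0=Q_f(P)$ and $Q_1=Q_f(P')$. For $|\zeta|\le\varepsilon_0/\varepsilon$,
$$\|Q_\zeta\|_1\le\sum_{u}\|f_1(u\mid\cdot)\|_p\le\sum_u\big(\mathbb Ef_1(u\mid\cdot)\big)^{1/p}\le K^{1-1/p}\le e.$$

If $\varepsilon\le\varepsilon_0$, apply the Schwarz lemma to each norm-one linear functional of $Q_\zeta-Q_0$. This gives $\|Q_1-Q_0\|_1\le4\varepsilon/\varepsilon_0$. If $\varepsilon>\varepsilon_0$, the same bound is trivial. ∎

Call a source $P$ *$\Lambda$-stable* if
$$\|Q_f(P')-Q_f(P)\|_1\le\Lambda\|P'-P\|_1$$
for every strategy $f$ with the given output alphabets and every distribution $P'$ on $\Omega$ with the same one-party marginals as $P$. The support of $P'$ is unrestricted.

**Lemma 6.** A two-party source with $\rho<1$ is $\Lambda$-stable for $\Lambda=256L/(\alpha^2(1-\rho))$. An $m$-party source with $S=\Omega$ is $\Lambda$-stable for $\Lambda=1024mL/\alpha^2$.

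*Proof.* The first statement follows from Lemma 5, since $\beta\ge\alpha$ and $\varepsilon\le\|P'-P\|_1/\alpha$.

For the second, put $\theta=\|P'-P\|_1/\alpha$. The claim is trivial unless $\theta\le1/2$. Let $U$ be uniform on $\Omega$, and put $\eta=\alpha s\le 1$. For some distribution $R$,
$$P=(1-\eta)R+\eta U,\qquad P'=(1-\eta)R+\eta\mu,\qquad\text{where } \mu=U+\frac{P'-P}{\eta} .$$
Here $\mu$ has uniform one-party marginals and $|\mu/U-1|\le\theta$. Conditioning on which samples come from $R$, and on their values, leaves a strategy on the other samples. So it suffices to compare $U$ and $\mu$ for an arbitrary strategy.

Let $\mu_j$ be the product of the marginal of $\mu$ on the first $j$ parties with the uniform distribution on the rest. Then $\mu_1=U$ and $\mu_m=\mu$. To compare $\mu_{j-1}$ with $\mu_j$, regard party $j$ as $X$ and all other parties together as $Y$. The two laws have the same $X$-marginal and the same $Y$-marginal, and $\mu_{j-1}$ makes $X$ and $Y$ independent.

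Lemma 5 therefore applies with $\rho=0$, $\beta\ge\alpha$ and $\varepsilon\le2\theta/(1-\theta)\le4\theta$. Summing over $j$ gives the bound $1024mL\theta/\alpha$. ∎

## 4. Proof of Theorem 1

**Proposition 7.** Let $P$ be $\Lambda$-stable and let $f$ be an $n$-sample strategy. For every $D\ge1$ there are maps $\Gamma_j:\mathcal X_j^D\to\mathcal X_j^n$ such that the strategy $g_j(\cdot\mid w)=f_j(\cdot\mid\Gamma_jw)$ satisfies
$$\|Q_g(P)-Q_f(P)\|_1\le\frac{Cm(\Lambda\alpha^{-1/2}+L\alpha^{-3})}{\sqrt D}.$$

*Proof.* We may assume
$$\sqrt D\ge C_0mL\alpha^{-3} \tag{4}$$
for a large absolute constant $C_0$, since otherwise the claim is trivial. The *type* of a word is its empirical distribution.

**Construction.** For each distribution $\nu$ on $\mathcal X_j$, a maximal coupling gives a channel $R_j^\nu$ that maps $\nu$ to the marginal $P_j$. On an input drawn from $\nu$, it changes the letter with probability $d_{\rm TV}(\nu,P_j)$.

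Choose the following independently:

- a uniformly random map $h:[n]\to[D]$;
- for each $i\in[n]$, $j\in[m]$, $w\in\mathcal X_j^D$ and $x\in\mathcal X_j$, a letter $\xi(i,j,w,x)\sim R_j^{\operatorname{type}(w)}(\cdot\mid x)$.

Define
$$(\Gamma_jw)_i=\xi(i,j,w,w_{h(i)}).$$
These choices will be fixed at the end, so the parties need no shared randomness.

For a word $z$ over $\Omega$, let $z^j$ be party $j$'s view of it. For $a\in S^D$, let $\Gamma a\in\Omega^n$ be the word with views $\Gamma_ja^j$. For an output tuple $u$, put $\Phi_u(z)=\prod_jf_j(u_j\mid z^j)$. For a type $\tau$, let $Q^\tau(u)$ be the average of $\Phi_u(\Gamma a)$ over all $a\in S^D$ of type $\tau$. Then
$$Q_g(P)=\mathbb E_\tau Q^\tau,$$
where $\tau$ is the type of $D$ samples from $P$.

**The mean.** Fix $a$ of type $\tau$. Over the choice of $\Gamma$, the $n$ entries of $\Gamma a$ are independent. Their common law $P_\tau$ is obtained from $\tau$ by applying the channels $R_j^{\tau_j}$. It has the same one-party marginals as $P$, and
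$$\|P_\tau-P\|_1\le(m+1)\|\tau-P\|_1 .$$
Thus $\mathbb E_\Gamma Q^\tau=Q_f(P_\tau)$. Since $\mathbb E\|\tau-P\|_1\le\sqrt{s/D}\le(\alpha D)^{-1/2}$, stability gives
$$\mathbb E_\tau\|Q_f(P_\tau)-Q_f(P)\|_1\le\frac{(m+1)\Lambda}{\sqrt{\alpha D}}. \tag{5}$$

Call $\tau$ *good* if $\tau(z)\ge\alpha/2$ for all $z\in S$. By Markov's inequality,
$$\Pr[\tau\text{ is not good}]\le2\alpha^{-3/2}D^{-1/2}. \tag{6}$$

**The variance.** Fix a good $\tau$, and write $q_u=Q_f(P_\tau)(u)$. For $z\in S^n$, let $\Psi_u(z)$ be the expectation of $\Phi_u$ after the channels $R_j^{\tau_j}$ are applied independently to all letters of $z$. Then $0\le\Psi_u\le1$, and $\Psi_u$ has mean $q_u$ under $\tau^n$.

For $d<L$, let $W_d(u)$ be the degree-$d$ weight of $\Psi_u$ in $L^2(\tau^n)$. Let $W_L(u)$ be its total weight in degrees at least $L$.

Let $a,a'$ be independent uniform words of type $\tau$, and let $\pi$ be the type of the word $((a_l,a'_l))_{l\le D}$. Define an operator $A$ on $L^2(\tau)$ by
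$$\langle\phi,A\psi\rangle=\mathbb E_{(z,z')\sim\pi}\,\phi(z)\psi(z').$$
It fixes constants and preserves the mean-zero subspace. Let $\kappa\le1$ be its norm on that subspace. Since $\mathbb E\pi=\tau\otimes\tau$, the operator $\mathbb EA$ vanishes on that subspace.

Call $(a,a')$ *exceptional* if $a^j=a'^j$ for some $j$ with $|\mathcal X_j|\ge2$. For each such $j$, goodness implies that at least $2^{\alpha D/2}$ words have type $\tau_j$. So exceptional pairs have probability at most $m2^{-\alpha D/2}$.

For a pair that is not exceptional, $\Gamma a$ and $\Gamma a'$ are independent given $h$. Hence
$$\mathbb E_\Gamma[\Phi_u(\Gamma a)\Phi_u(\Gamma a')]=\langle\Psi_u,A^{\otimes n}\Psi_u\rangle .$$
For an exceptional pair, the left side is at most $q_u$ and the right side is nonnegative.

The operator $A^{\otimes n}$ preserves each Efron–Stein subspace, and has norm at most $\kappa^{|J|}$ on the one indexed by $J$. Degree zero contributes $q_u^2$ to the inner product. The degree-one contribution is linear in $A$, so it has expectation zero. Averaging over $a,a'$ gives
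$$\operatorname{Var}_\Gamma Q^\tau(u)\le\sum_{d=2}^L\mathbb E[\kappa^d]\,W_d(u)+m2^{-\alpha D/2}q_u. \tag{7}$$

We estimate the two factors in the sum. Bounding $\kappa$ by the Hilbert–Schmidt norm,
$$\kappa^2\le4\alpha^{-2}\sum_{z,z'\in S}\big(\pi(z,z')-\tau(z)\tau(z')\big)^2.$$
Each $D\pi(z,z')$ is hypergeometric. By (T2), each difference has $L^d$ norm at most $C\sqrt{d/D}$. Minkowski's inequality in $L^{d/2}$ now gives
$$(\mathbb E\kappa^d)^{1/d}\le C\alpha^{-2}\sqrt{d/D}\qquad(d\ge2). \tag{8}$$

For $2\le d<L$, apply (T1) with $\lambda=\alpha/2$ and $r=2L/d$. Since $\sum_uq_u^{1-1/r}\le K^{1/r}\le e^{d/2}$,
$$\sum_u\sqrt{W_d(u)}\le\Big(\frac{4eL}{\alpha d}\Big)^{d/2}. \tag{9}$$
This also holds for $d=L$, because $W_L(u)\le q_u$ and $\sum_u\sqrt{q_u}\le\sqrt K\le e^{L/2}$.

Take square roots in (7), sum over $u$, and use (8) and (9). We obtain
$$\mathbb E_\Gamma\|Q^\tau-Q_f(P_\tau)\|_1\le\sum_{d=2}^L\Big(\frac{CL}{\alpha^3\sqrt D}\Big)^{d/2}+\sqrt{mK2^{-\alpha D/2}}\le\frac{C'L}{\alpha^3\sqrt D}. \tag{10}$$
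In the last step, (4) makes the series geometric with ratio at most $1/2$, and it gives $mK\le2^{\alpha D/4}$.

By (5), (6) and (10), the required bound holds on average over $\Gamma$. It therefore holds for some $\Gamma$. ∎

Proposition 7 and Lemma 6 prove Theorem 1(b), and Theorem 1(a) for $\rho<1$.

If $\rho=1$, there are nonconstant functions with $\phi(X_1)=\psi(X_2)$ almost surely. From $D$ samples the parties obtain a common random variable whose atoms have mass at most $(1-\alpha)^D$. Assigning these atoms greedily to output pairs generates any target within $Ke^{-\alpha D}$. This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

The target encodes an $n\times n'$ sign matrix in correlations of size about $n^{-1/2}$. We show that a simulation from $D$ samples approximates this matrix by one of rank at most $D+n/4096$.

Fix $\rho\in(0,1)$, and put
$$\varepsilon=\frac{\rho(1-\rho)}{4000},\qquad B=\sqrt{3/\varepsilon}.$$
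Let $n\ge4096$ be a power of two. Let $n'=\lambda n$, where $\lambda$ is a sufficiently large power of two depending only on $\rho$. For an $n\times n'$ matrix $M$, write $|M|_{\rm av}$ for the average absolute value of its entries and $\|M\|_*$ for its trace norm.

### A sign matrix

There is $\sigma\in\{\pm1\}^{n\times n'}$ such that
$$\|\sigma\|_{\rm op}\le(1+\varepsilon)\sqrt{n'},\qquad |\sigma-M|_{\rm av}\ge\tfrac1{10}\ \text{ whenever }\operatorname{rank}M\le n/1024. \tag{11}$$

To see this, choose $\sigma$ at random. The first property holds with high probability by (T5).

The entries of a matrix of rank at most $n/1024$ are quadratic polynomials in $nn'/512$ variables. By (T4), these matrices have at most $2^{0.03nn'}$ sign patterns without zeros. If $|\sigma-M|_{\rm av}<1/10$, we may perturb the factors of $M$ so that no entry vanishes. Then $\sigma$ differs from $\operatorname{sign}M$ in less than a tenth of its entries.

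A Hamming ball of that radius has at most $2^{0.47nn'}$ elements. So the second property fails with probability at most $2^{-nn'/2}$.

### The target

Choose an integer $2\le t=O_\rho(\log n)$ with
$$\rho^tB\sqrt{nn'}\le\varepsilon/\sqrt n. \tag{12}$$
Choose a matrix $H$ over $\mathbb F_2$, with $\log_2n'$ rows and $\ell=O_\rho(\log n)$ columns, such that every nonempty sum of rows has Hamming weight greater than $2t$. A random matrix works, by the Chernoff bound and a union bound. Let $H_0$ consist of its first $\log_2n$ rows. We identify $\pm1$ bits with elements of $\mathbb F_2$, and the ranges of $H_0$ and $H$ with $[n]$ and $[n']$.

Split $2\ell+n$ samples into blocks of lengths $\ell,\ell,n$. Alice sees $(x',x'',x)$ and Bob sees $(y',y'',y)$. Put $I=H_0x'$ and $J=Hy''$.

- Alice outputs $(x',x'',U)$, where $U=x_I$.
- Bob outputs $(y',y'',V)$, where $V$ is $n^{-1/2}\sum_i\sigma_{iJ}y_i$ clipped to $[-B,B]$.

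Let $Q$ be the output law. It has $K\le2^{4\ell+1}(n+1)=n^{O_\rho(1)}$.

Under $Q$, the indices $I,J$ are independent and uniform. By symmetry,
$$\mathbb E[U\mid I]=0,\qquad \mathbb EV^2\le1,\qquad \mathbb E[UV\mid I=i,J=j]=\frac{\rho\beta\sigma_{ij}}{\sqrt n}. \tag{13}$$
Here $\beta=\mathbb E[Z\operatorname{clip}(Z)]$, where $Z$ is a normalized sum of $n$ independent signs. Since $\mathbb EZ^4\le3$, we have $1-\varepsilon\le\beta\le1$.

Suppose a strategy on $D$ samples $(a,b)\sim\mathrm{DSBS}(\rho)^D$ comes within $\delta$ of $Q$, where
$$\delta\le\frac{c_\rho}{\sqrt n\log n} \tag{14}$$
and $c_\rho>0$ is sufficiently small. We prove that $D\ge n/2048$.

### Step 1: the indices are parities of source coordinates

Consider one of Alice's first $2\ell$ output bits and the corresponding bit of Bob. Let $\phi(a)$ and $\psi(b)$ be their conditional means. Both functions have mean at most $2\delta$ in absolute value. If $W$ is the degree-one weight of $\phi$, then
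$$\rho-2\delta\le\sum_{T\subseteq[D]}\rho^{|T|}\hat\phi(T)\hat\psi(T)\le4\delta^2+\frac{\rho W+\rho^2(1-W)}2+\frac\rho2 .$$
So $\eta:=1-W=O_\rho(\delta)$.

We have $\mathbb E(1-|\phi|)\le\eta$. Hence the output bit equals $\operatorname{sign}\phi$ except with probability at most $\eta$. Also, $\operatorname{sign}\phi$ is within $L^2$ distance $2\sqrt\eta$ of the degree-one part of $\phi$. By (T3), the output bit equals a fixed signed coordinate of $a$ except with probability $O_\rho(\delta)$.

Different output bits correspond to different coordinates, since their correlations are at most $2\delta$ in absolute value. The same reasoning applies to Bob.

Replace all these output bits by the corresponding signed coordinates. The new strategy has error $\delta'=O_\rho(\ell\delta)$. By (14), we may assume
$$2B^2\delta'\le\varepsilon/\sqrt n. \tag{15}$$

The index $I$ computed from Alice's output is now a uniformly distributed function of $a$. Each fibre $\{I=i\}$ is an affine subspace. By the choice of $H$, every nonconstant character of degree at most $2t$ has mean zero on it. Consequently, the characters of degree at most $t$ are orthonormal on every fibre of $I$. The same holds for $J$.

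### Step 2: the correlation matrix

For the new strategy, define
$$F_i(a)=n\mathbf 1_{I=i}\,\mathbb E[U\mid a],\qquad G_j(b)=n'\mathbf 1_{J=j}\,\mathbb E[V\mid b],$$
$$M_{ij}=\mathbb E[F_i(a)G_j(b)]=\sum_T\rho^{|T|}\hat F_i(T)\hat G_j(T).$$
By (13), $|M-\rho\beta\sigma/\sqrt n|_{\rm av}\le2B\delta'$.

The term $T=\varnothing$ has average absolute value at most $2B\delta'$, because $\frac1n\sum_i|\hat F_i(\varnothing)|\le2\delta'$ and $|\hat G_j(\varnothing)|\le B$. The terms with $|T|>t$ contribute at most $\rho^t\|F_i\|_2\|G_j\|_2\le\varepsilon/\sqrt n$ to each entry, by (12).

Let $M_1$ be the part of $M$ with $|T|=1$, and $M_2$ the part with $2\le|T|\le t$. Using (15) and $1-\beta\le\varepsilon$, we get
$$\operatorname{rank}M_1\le D,\qquad \Big|M_1+M_2-\frac{\rho\sigma}{\sqrt n}\Big|_{\rm av}\le\frac{4\varepsilon}{\sqrt n}. \tag{16}$$

### Step 3: the nonlinear part has small trace norm

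Let $w_1$ and $w_2$ be the sums of
$$\frac1{2n}\sum_i\hat F_i(T)^2+\frac1{2n'}\sum_j\hat G_j(T)^2$$
over $|T|=1$ and over $2\le|T|\le t$, respectively. Bessel's inequality on each fibre gives
$$w_1+w_2\le\tfrac12(\mathbb EU^2+\mathbb EV^2)\le1+\varepsilon .$$
The inequality $\|XY^{\mathsf T}\|_*\le\|X\|_F\|Y\|_F$ gives
$$\|M_1\|_*\le\rho w_1\sqrt{nn'},\qquad\|M_2\|_*\le\rho^2w_2\sqrt{nn'}.$$

Take the inner product of $M_1+M_2$ with $\sigma$. By (16) and the norm bound in (11),
$$\rho-4\varepsilon\le(1+\varepsilon)(\rho w_1+\rho^2w_2)\le(1+\varepsilon)\big(\rho(1+\varepsilon)-\rho(1-\rho)w_2\big).$$
It follows that $\rho(1-\rho)w_2\le6\varepsilon$.

Let $M_2'$ retain the largest $r=n/4096$ singular values of $M_2$. Then $\|M_2-M_2'\|_F\le\|M_2\|_*/\sqrt r$, so
$$|M_2-M_2'|_{\rm av}\le\frac{\rho^2w_2}{\sqrt r}\le\frac{384\,\varepsilon}{(1-\rho)\sqrt n}.$$
Combining this with (16),
$$\Big|\sigma-\frac{\sqrt n}\rho(M_1+M_2')\Big|_{\rm av}\le\frac{388\,\varepsilon}{\rho(1-\rho)}<\frac1{10}.$$
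By (11), $D+n/4096>n/1024$. Hence $D\ge n/2048$.

Given a small $\delta$, take $n$ to be the largest power of two satisfying (14). Then $n=\Theta_\rho(\delta^{-2}/\log^2(1/\delta))$ and $K\le\delta^{-O_\rho(1)}$. ∎

## 6. Proof of Theorem 3

The channels of Section 4 can move a sample outside $S$, which may destroy the correlations among three or more parties. We now use only operations that preserve $S$.

A *substitution* replaces each argument of a function on $S^n$ by a constant in $S$ or by a variable. A variable may be used several times. Substitutions compose, and the parties can carry out a substitution locally, each on its own components.

Let $\Delta_K$ be the probability simplex in $\mathbb R^K$. Theorem 3 follows by applying the next result to $\Phi(z)=\big(\prod_jf_j(u_j\mid z^j)\big)_u$.

**Theorem 8.** For every $\Phi:S^n\to\Delta_K$, some substitution produces a function $\Phi'$ of at most $(CK/(\alpha^4\delta))^{16sK}$ variables such that
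$$\|\mathbb E\Phi'-\mathbb E\Phi\|_1\le\delta.$$
Both expectations are over independent $P$-distributed variables.

Write $|\cdot|$ for the Euclidean norm on $\mathbb R^K$. Put $k=sK$ and
$$n_0=\Big(\frac{C_0K}{\alpha^4\delta}\Big)^{16k},$$
where $C_0$ is a large absolute constant.

**Lemma 9.** Let $n>n_0$, $b=\lfloor n^{1/8}\rfloor$ and $\Phi:S^n\to\Delta_K$. There is a random substitution leaving $n-3b$ variables for which the change $X\in\mathbb R^K$ in the mean satisfies
$$|\mathbb EX|\le C\alpha^{-3}\,b\,n^{-1-1/16},\qquad \mathbb E|X|^2\le C\alpha^{-3}\,b\,n^{-1-1/(8k)}.$$
The constant $C$ does not depend on $C_0$.

*Proof.* The Efron–Stein components of $\Phi$ satisfy
$$\sum_J\|\Phi_J\|_2^2\le1,\qquad\|\Phi_J\|_\infty\le\alpha^{-|J|/2}\|\Phi_J\|_2. \tag{17}$$

**A cluster of similar coordinates.** Regard each $\Phi_{\{i\}}$ as an element of the $k$-dimensional space $L^2(P;\mathbb R^K)$. At least $n/2$ of them lie in the ball of radius $R=\sqrt{2/n}$ about zero. Put $\eta=3n^{-1/(16k)}\le1$. This ball can be covered by at most $(3/\eta)^k=n^{1/16}$ balls of radius $\eta R$.

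Hence there is a set $\mathcal C$ of $M\ge n^{15/16}/2$ coordinates whose components lie in the large ball and in one small ball. Let $\psi$ be the average of these components, and put $\xi_i=\Phi_{\{i\}}-\psi$ for $i\in\mathcal C$. Then
$$\mathbb E_P\psi=0,\qquad\|\psi\|_\infty\le\frac R{\sqrt\alpha},\qquad\sum_{i\in\mathcal C}\xi_i=0,\qquad\|\xi_i\|_\infty\le G:=\frac{2\eta R}{\sqrt\alpha}.$$

**The substitution.** Choose random nonnegative integers $(c_z)_{z\in S}$ with sum $2b$ such that the errors $e_z=c_z-2bP(z)$ satisfy $\mathbb Ee_z=0$ and $|e_z|\le1$. For example, partition $[0,2b)$ into intervals of lengths $2bP(z)$, and count the points of a uniformly shifted integer lattice in each interval.

Form a word $w$ of length $4b$. Its first $2b$ entries are constants, with $c_z$ copies of each $z$. Its remaining entries are
$$y_1,y_1,y_2,y_2,\dots,y_b,y_b,$$
where the $y_t$ are new variables. Independently choose a uniform injection $\iota:[4b]\to\mathcal C$. Substitute $w_l$ for coordinate $\iota(l)$, and leave the other coordinates unchanged. This leaves $n-3b$ variables.

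Every component involving an unchanged coordinate still has mean zero. Thus $X=\sum_{d\ge1}X_d$, where $X_d$ is the sum of the substituted components $\Phi_J$ with $J\subseteq\operatorname{im}\iota$ and $|J|=d$, averaged over $y\sim P^b$.

**Degree one.** The variable entries contribute zero, so
$$X_1=\sum_ze_z\psi(z)+\sum_{l\le2b}\xi_{\iota(l)}(w_l).$$
Both sums have mean zero. The first has norm at most $sR/\sqrt\alpha$.

For the second, condition on the constants. Since $\sum_i\xi_i=0$, for distinct $l,l'\le 2b$ we have
$$\mathbb E_\iota\langle\xi_{\iota(l)}(w_l),\xi_{\iota(l')}(w_{l'})\rangle=-\frac1{M(M-1)}\sum_{i\in\mathcal C}\langle\xi_i(w_l),\xi_i(w_{l'})\rangle .$$
This is at most $G^2/(M-1)$ in absolute value. The second sum therefore has second moment at most $4bG^2$. Hence
$$\mathbb EX_1=0,\qquad\mathbb E|X_1|^2\le C\alpha^{-3}\,\frac{1+b\eta^2}n. \tag{18}$$

**Higher degrees.** A fixed $d$-subset of $[4b]$ is mapped by $\iota$ to a uniform $d$-subset of $\mathcal C$. By (17) and Minkowski's inequality,
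$$(\mathbb E|X_d|^2)^{1/2}\le\alpha^{-d/2}\binom{4b}d\binom Md^{-1/2}\le\theta^d, \tag{19}$$
where
$$\theta=\frac{4b}{\sqrt{\alpha M}}\le6\alpha^{-1/2}n^{-11/32}\le\frac12 .$$

**Cancellation in degree two.** We need a better bound than (19) on the mean of $X_2$. Let $\chi(z,z')$ be the average, over ordered pairs $i\ne j$ in $\mathcal C$, of $\Phi_{\{i,j\}}$ evaluated with $z$ in coordinate $i$ and $z'$ in coordinate $j$. It has $P$-mean zero in each argument. By (17),
$$\|\chi\|_\infty\le\alpha^{-1}\binom M2^{-1/2}\le\frac2{\alpha M}.$$
Averaging over $\iota$ gives
$$\mathbb EX_2=\frac12\,\mathbb E\sum_{l\ne l'}\chi(w_l,w_{l'}).$$

Put $\bar\chi=\sum_zP(z)\chi(z,z)$. A term containing a variable has mean zero unless both entries are that same variable. So the terms containing variables contribute $b\bar\chi$. The pairs of constants contribute
$$\frac12\,\mathbb E\Big[\sum_{z,z'}c_zc_{z'}\chi(z,z')-\sum_zc_z\chi(z,z)\Big]=\frac12\,\mathbb E\sum_{z,z'}e_ze_{z'}\chi(z,z')-b\bar\chi .$$
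The two multiples of $\bar\chi$ cancel, leaving
$$|\mathbb EX_2|\le\frac{s^2}{\alpha M}\le\frac1{\alpha^3M}. \tag{20}$$

**Conclusion.** By (18), (19) and (20),
$$|\mathbb EX|\le\frac1{\alpha^3M}+2\theta^3\le C\alpha^{-3}n^{-15/16},$$
$$\mathbb E|X|^2\le2\,\mathbb E|X_1|^2+8\theta^4\le C\alpha^{-3}\,\frac{1+b\eta^2}n .$$
Since $b\ge n^{1/8}/2$ and $\eta^2=9n^{-1/(8k)}$, the lemma follows. ∎

*Proof of Theorem 8.* Apply Lemma 9 repeatedly until at most $n_0$ variables remain. Let $n_t$, $b_t$ and $X^{(t)}$ be the quantities at step $t\ge1$. The numbers $n_t$ are deterministic, and $n_{t+1}=n_t-3b_t\ge n_0/2$. For $0<\gamma\le1$,
$$\sum_tb_tn_t^{-1-\gamma}\le\frac13\int_{n_0/2}^\infty x^{-1-\gamma}\,dx\le\frac{n_0^{-\gamma}}\gamma .$$

The bounds of Lemma 9 hold conditionally on all earlier steps. Write each $X^{(t)}$ as its conditional mean plus a martingale difference. The martingale differences are orthogonal, so
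$$\mathbb E\Big|\sum_tX^{(t)}\Big|\le C\alpha^{-3}n_0^{-1/16}+\big(C\alpha^{-3}k\,n_0^{-1/(8k)}\big)^{1/2}\le C'\alpha^{-3}\sqrt k\;n_0^{-1/(16k)}.$$
Some outcome satisfies this bound. Passing to the $\ell_1$ norm costs a factor $\sqrt K$, and $\sqrt{kK}\le K/\alpha$. The final error is thus at most
$$C'\alpha^{-4}K\,n_0^{-1/(16k)}=\frac{C'\delta}{C_0}\le\delta .$$
This proves Theorems 8 and 3. ∎

## 7. Remaining questions

Theorem 2 uses output alphabets that grow polynomially in $1/\delta$. We have not determined the optimal exponent of $1/\delta$ for fixed output alphabets, or the optimal power of $\log K$. We also do not know whether a bound polynomial in both $K$ and $1/\delta$ holds for every multiparty source.
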